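\documentclass[11pt]{amsart}
\usepackage{amssymb,url}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\op}{\operatorname}
\newcommand{\ed}{\op{ed}}
\newcommand{\GL}{\op{GL}}
\newcommand{\Gal}{\op{Gal}}
\newcommand{\Spec}{\op{Spec}}
\newcommand{\trdeg}{\op{trdeg}}
\newcommand{\rank}{\op{rank}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\Tor}{\op{Tor}}
\newcommand{\gr}{\op{gr}}
\newcommand{\ini}{\op{in}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ka}{k_{\mathrm{alg}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ov}{\overline}

\begin{document}
\title{Essential $p$-dimension of extensions of $p$-groups by tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
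\subjclass[2020]{20G15, 14L30, 11E72}
\keywords{Essential dimension, algebraic torus, generically free representation, covariant}

\begin{abstract}
Let $G$ be an extension of a finite $p$-group by a torus over a field of characteristic $\ne p$. L\"otscher, MacDonald, Meyer and Reichstein conjectured that the essential $p$-dimension of $G$ is computed by its smallest $p$-generically free representation. Reichstein and Scavia proved this when the $p$-group is diagonalizable. We prove it in general, and show how to obtain such a representation from any smallest $p$-faithful one. As a consequence, essential $p$-dimension is additive on all algebraic groups with solvable connected component.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We fix a prime $p$ and a base field $k$ of characteristic different from $p$, with algebraic closure $\ka$. Algebraic groups are affine. Representations are finite-dimensional and defined over the base field.

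Let $G$ be an algebraic group over $k$ and let $\tau$ be a $G$-torsor over a field $K\supset k$. The \emph{essential dimension} of $\tau$ is the least transcendence degree over $k$ of an intermediate field over which $\tau$ can be defined. If one may first replace $K$ by a finite extension of degree prime to $p$, one obtains the \emph{essential $p$-dimension} of $\tau$. The suprema of these numbers over all $K$ and $\tau$ are written $\ed_k(G)$ and $\ed_k(G;p)$; see \cite{BF,Re} for background. A field is \emph{$p$-closed} if all its finite extensions have $p$-power degree. Replacing $k$ by a $p$-closure $k^{(p)}$ does not affect $\ed_k(G;p)$ \cite[Lemma 3.3]{LMMR1}, so we will mostly work over $p$-closed fields and omit the subscript $k$.

This paper is about groups which fit into an exact sequence
\begin{equation}\label{e.basic}
1\to T\to G\to F\to 1,
\end{equation}
where $T$ is a torus and $F$ is a finite $p$-group. The torus need not be split, $F$ need not be constant, and the sequence need not split. A representation of $G$ is \emph{$p$-faithful} if its kernel $N$ is finite of order prime to $p$. It is \emph{$p$-generically free} if, in addition, $G/N$ acts freely on a dense open subset. Following \cite{RS}, we write $\eta(G)$ and $\rho(G)$ for the least dimensions of representations of these two kinds. Building on the theorem of Karpenko and Merkurjev \cite{KM} for finite $p$-groups, L\"otscher, MacDonald, Meyer and Reichstein proved the following; see \cite[Theorem 1.3(a) and the discussion before Conjecture 1.5]{LMMR1} or \cite[Theorem 1.1]{LMMR3}.

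\begin{thm}\label{thm.lmmr}
Let $G$ be as in \eqref{e.basic}, over a $p$-closed field. Then
\[ \eta(G)-\dim G\le \ed(G;p)\le \rho(G)-\dim G. \]
\end{thm}

The two bounds agree if $G=T\times F$, and in this case $\ed(G)=\ed(G;p)$; see \cite[Theorem 1.3(b),(c)]{LMMR1} and also \cite{LMMR2}. They agree more generally for the tame groups of \cite[Theorem 1.3]{LMMR3}. However, they already differ for $G=\mathrm{O}_2$ and $p=2$. It was conjectured in \cite[Conjecture 1.5]{LMMR1} that the upper bound is always the true value, and the question is among the open problems in \cite[Section 7.9]{Re}. Huruguen settled it for semi-direct products $\mathbb{G}_m^n\rtimes\ZZ/p\ZZ$ (see the introduction to \cite{RS}). To our knowledge the strongest result so far is that of Reichstein and Scavia \cite[Theorem 1.2]{RS}, who proved the conjecture when $F$ is diagonalizable.

We will prove the conjecture in full, together with a formula for $\rho(G)$. For a subgroup $A\subset G$, let $f(G,A)$ be the least dimension of a representation of $G$ which is faithful on $A$. Given a faithful representation $V$ of $G$, define
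\begin{itemize}
\item $S\subset F$ as the kernel of the action of $F$ on $\ka(V)^T$;
\item $T_S\subset T$ as the subtorus such that $T/T_S$ has character lattice $X(T)^S$;
\item $\ov G=G/T_S$, and $\ov S\subset\ov G$ as the kernel of the action of $\ov G$ on $\ka(V)^{T_S}$.
\end{itemize}
We will see in Section~\ref{sect.Gbar} that both $\ov S$ and the stabilizer of a general point of $V$ map isomorphically onto $S$.

\begin{thm}\label{thm.main}
Let $G$ be an extension of a finite $p$-group by a torus, defined over a $p$-closed field $k$ of characteristic $\ne p$.

\smallskip
(a) $\ed(G;p)=\rho(G)-\dim G$.

\smallskip
(b) Let $V$ be any $p$-faithful representation of dimension $\eta(G)$, and form $\ov G$ and $\ov S$ from the image of $G$ in $\GL(V)$. Then
\[ \rho(G)=\eta(G)+f(\ov G,\ov S). \]

(c) $\ed(G)=\ed(G;p)$.
\end{thm}

Thus over an arbitrary field of characteristic $\neq p$ we have $\ed_k(G;p)=\rho(G_{k^{(p)}})-\dim G$. If $F$ is diagonalizable, then $f(\ov G,\ov S)$ is the $p$-rank of $S$, and part (b) becomes the formula of \cite[Theorem 1.2(b)]{RS}. In general the $p$-rank is too small; see Example~\ref{ex.norm}. The hypothesis on the characteristic cannot be dropped, since in characteristic $p$ the group $\ZZ/p\ZZ$ has essential dimension $1$ and no faithful character.

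Theorem~\ref{thm.main} determines the essential $p$-dimension of every algebraic group with solvable connected component (Lemma~\ref{lem.solvable}). It also yields the following result, which was proved in \cite[Theorem 1.4]{LMMR3} for groups \eqref{e.basic} with $\eta=\rho$.

\begin{thm}\label{thm.additive}
Let $H_1$ and $H_2$ be algebraic groups with solvable connected components, over any field $k$ of characteristic $\ne p$. Then
\[ \ed_k(H_1\times H_2;p)=\ed_k(H_1;p)+\ed_k(H_2;p). \]
\end{thm}

For semi-direct products the answer can be read off from the character lattice. Taking $F=\{1\}$ below recovers the formula for tori in \cite[Theorem 1.4]{LMMR1}.

\begin{thm}\label{thm.lattice}
Let $k$ be $p$-closed and let $G=T\rtimes F$, where the $p$-group $F$ acts faithfully on the torus $T$. Among the subsets of $X(T)$ which are stable under $F$ and $\Gal(\ka/k)$ and generate a subgroup of finite index prime to $p$, choose one, $\Lambda$, of least cardinality. Let $R$ be the kernel of $\ZZ[\Lambda]\to X(T)$, and let $S$ be the kernel of the action of $F$ on $R$. Then
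\[ \ed(G)=\ed(G;p)=\rank R+f(F,S). \]
\end{thm}

As in \cite{RS}, we enlarge $V$ by a representation $U$ which removes the general stabilizer, and then show that $V\oplus U$ cannot be compressed. In \cite{RS} the representation $U$ is a sum of characters, which can be handled one divisor at a time. Our argument rests on two other points. The first is Proposition~\ref{prop.chart}: after a degeneration, \emph{any} non-degenerate covariant with values in a minimal representation can serve as a system of coordinates, up to an extension of degree prime to $p$. Because the degree stays prime to $p$, this can be applied twice in succession. The second is that the quotient of $V$ by $T_S$ is birationally a linear representation of $\ov G$. This makes the second application possible and also produces $U$.

Several ingredients are adapted from earlier work. Proposition~\ref{prop.degree} is an equivariant version of the incompressibility theorem for products of Severi--Brauer varieties in \cite[Section 2]{KM}, and its proof, including the use of a $p$th root of unity, is modelled on the one given there. The degeneration is a valuation-theoretic form of the multihomogenization of Kraft, L\"otscher and Schwarz \cite{KLS,Lo}. The choice of an invariant valuation of degree prime to $p$ follows the argument for divisors in \cite[Section 3]{RS}. Two recent papers contain related results, which we do not use. Yang \cite{Ya} expresses the essential $p$-dimension of finite gerbes through numbers of the type $f(\ov G,\ov S)$. Gu, Ofek and Yu \cite[Section 4]{GOY}, building on work of Ofek, bound $\ed(G;p)$ from below by means of centralizers of elementary abelian subgroups, under an anisotropy hypothesis.

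The paper is organized as follows. Section~\ref{sect.prelim} collects known facts and sets up the language of covariants. Propositions~\ref{prop.degree} and~\ref{prop.chart} are proved in Sections~\ref{sect.degree} and~\ref{sect.chart}, and the group $\ov G$ is studied in Section~\ref{sect.Gbar}. We prove Theorem~\ref{thm.main} in Sections~\ref{sect.ab} and~\ref{sect.c}, Theorem~\ref{thm.additive} in Section~\ref{sect.additive}, and Theorem~\ref{thm.lattice} in Section~\ref{sect.lattice}.

\section{Minimal representations and covariants}\label{sect.prelim}

Except in Section~\ref{sect.additive}, the field $k$ will be $p$-closed and $G$ will be as in \eqref{e.basic}. Then $k$ is perfect and contains a primitive $p$th root of unity, $\Gamma=\Gal(\ka/k)$ is a pro-$p$ group, and $G$ is smooth and linearly reductive. The central elements of $G(k)$ of order dividing $p$ form a subgroup $C(G)$, isomorphic to a power of $\mu_p$.

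The following facts are Propositions 4.4 and 5.1, Lemma 5.4 and Theorem 6.1 of \cite{LMMR1}. They are published in \cite[Sections 3--6]{LMMR3}.

\begin{prop}\label{prop.known}
(a) A normal $k$-subgroup $N\subset G$ is finite of order prime to $p$ if and only if $N\cap C(G)=\{1\}$. In particular, $\eta(G)=f(G,C(G))$.

(b) The dimension of an irreducible representation of $G$ is a power of $p$.

(c) Some finite $p$-subgroup $F'\subset G$, defined over $k$, maps onto $F$.

(d) If $N\subset G$ is normal and finite of order prime to $p$, then $\ed(G;p)=\ed(G/N;p)$.
\end{prop}

We call a representation \emph{minimal for} $A\subset G$ if it is faithful on $A$ and has dimension $f(G,A)$.

\begin{lem}\label{lem.minimal}
Let $C\simeq\mu_p^r$ be a subgroup of $C(G)$ and let $V$ be minimal for $C$. Then $V=V_1\oplus\dots\oplus V_r$, where each $V_i$ is irreducible, $C$ acts on $V_i$ by a character $\chi_i$, and $\chi_1,\dots,\chi_r$ is a basis of $C^*=\Hom(C,\mu_p)$. If $C$ acts on a representation $M$ of $G$ by the character $\chi_1^{a_1}\cdots\chi_r^{a_r}$ and $p\nmid a_j$, then $\dim V_j$ divides $\dim M$.
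\end{lem}

\begin{proof}
The split central subgroup $C$ acts on each irreducible summand of $V$ by a character. Faithfulness on $C$ means that these characters span $C^*$, and by minimality they form a basis. For the last assertion we may take $M$ to be irreducible. Replacing $V_j$ by $M$ gives a representation which is still faithful on $C$, so $\dim M\ge\dim V_j$. Both numbers are powers of $p$.
\end{proof}

To treat the actions of $G$ and $\Gamma$ together, we use the abstract group
\[ \cG=G(\ka)\rtimes\Gamma. \]
Every finite quotient of $\cG$ is a $p$-group. Indeed, $T(\ka)$ is divisible, and every element of the pro-$p$ group $F(\ka)\rtimes\Gamma$ is an $\ell$th power for each prime $\ell\ne p$. Hence \emph{every finite $\cG$-orbit has $p$-power cardinality}.

\begin{defn}
A \emph{$G$-field} is a field $\Omega\supset\ka$ with an action of $\cG$ by automorphisms, which induces on $\ka$ the natural action through $\Gamma$. A \emph{covariant} of $\Omega$ with values in a representation $Y$ is a $\cG$-fixed element $y\in\Omega\otimes_{\ka}Y_{\ka}$; equivalently, it is a $\cG$-equivariant $\ka$-morphism $\Spec\Omega\to Y_{\ka}$. Its coordinates in a basis of $Y$ generate a $\cG$-stable subfield $\ka(y)$. We say that $y$ is
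\begin{itemize}
\item \emph{generic}, if its coordinates are algebraically independent over $\ka$;
\item a \emph{chart} of $\Omega$, if it is generic and $[\Omega:\ka(y)]$ is finite and prime to $p$;
\item \emph{non-degenerate}, if all its components with respect to a fixed decomposition of $Y$ into irreducible summands are non-zero.
\end{itemize}
\end{defn}

If $y$ is generic, we identify $\ka(y)$ with the function field $\ka(Y)$. We will also need a standard fact about fixed fields.

\begin{lem}\label{lem.artin}
Let a group $H$ act on a field $\Omega$, and let $E$ be an $H$-stable subfield. Then $E$ and $\Omega^H$ are linearly disjoint over $E^H$. In particular, if $[\Omega:E]$ is finite, it is divisible by $[\Omega^H:E^H]$.
\end{lem}

\begin{proof}
Suppose $\sum a_ib_i=0$ is a shortest non-trivial relation with $a_i\in E$ among elements $b_i\in\Omega^H$ which are linearly independent over $E^H$. We may assume $a_1=1$. For $h\in H$ the relation $\sum(h(a_i)-a_i)b_i=0$ is shorter, hence trivial. So all $a_i$ lie in $E^H$, a contradiction.
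\end{proof}

\section{A congruence for degrees}\label{sect.degree}

In this section and the next, $C\simeq\mu_p^r$ is a subgroup of $C(G)$, $V=V_1\oplus\dots\oplus V_r$ is minimal for $C$ as in Lemma~\ref{lem.minimal}, and $W$ is a representation of $G$ on which $C$ acts trivially. Put
\[ n_i=\dim V_i,\qquad P=\PP(V_1)\times\dots\times\PP(V_r),\qquad d=\dim P. \]

\begin{prop}\label{prop.degree}
Let $Z\subset P\times P\times W$ be a geometrically integral $G$-stable closed subvariety of dimension $d+\dim W$. Let $\delta_1$ and $\delta_2$ be the degrees of the two projections $Z\to P\times W$, where a non-dominant map has degree $0$. Then $\delta_1\equiv\delta_2\pmod p$.
\end{prop}

The proof uses the following lemma, in which $\Delta\psi(a)=\psi(a+1)-\psi(a)$.

\begin{lem}\label{lem.numerical}
Let $n$ be a power of $p$, and let $\psi\colon\ZZ\to\ZZ$ be a polynomial function of degree $\le m$ such that $n\mid\psi(a)$ whenever $p\nmid a$. If $n\nmid m+1$, then the constant $\Delta^m\psi$ is divisible by $p$.
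\end{lem}

\begin{proof}
Expanding $\psi$ in binomial coefficients, we find
\[ \Psi(t):=\sum_{a\ge0}\psi(a)t^a=\frac{g(t)}{(1-t)^{m+1}},\qquad g\in\ZZ[t],\quad g(1)=\Delta^m\psi. \]
Let $\zeta\in\mathbb{C}$ be a primitive $p$th root of unity and let $D=\ZZ[\zeta]/(n(1-\zeta))$. By hypothesis $\Psi(t)=\Psi(\zeta t)$ in $D[[t]]$. Hence
\[ g(t)(1-\zeta t)^{m+1}=g(\zeta t)(1-t)^{m+1}\quad\text{in } D[t]. \]
Put $s=1-t$ and suppose that $p\nmid g(1)$. Since $D$ is killed by a power of $p$, $g$ is a unit in $D[s]/(s^{m+1})$. Therefore $(1-\zeta t)^{m+1}=(1-\zeta+\zeta s)^{m+1}$ vanishes in this ring. Its coefficient at $s^m$ is $(m+1)(1-\zeta)\zeta^m$, and this is zero in $D$ only if $n\mid m+1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.degree}]
We may assume that $Z$ dominates $W$, since otherwise $\delta_1=\delta_2=0$. The generic fibre $Z_0$ of $Z\to W$ is then a projective variety of dimension $d$ over $k(W)$.

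Let $L_i$ and $L_i'$ be the pull-backs to $Z$ of $\mathcal{O}_{\PP(V_i)}(1)$ from the first and the second copy of $P$, with their natural $G$-linearizations. Put $M_i=L_i'\otimes L_i^{-1}$. The group $C$ acts trivially on $Z$ and on $M_i$, and acts on $L_i$ by $\chi_i^{-1}$. For $a,b\in\ZZ^r$ let $L^aM^b=\bigotimes_i L_i^{a_i}\otimes M_i^{b_i}$ and
\[ \Phi(a,b)=\sum_i(-1)^i\dim_{k(W)}H^i(Z_0,L^aM^b). \]
We claim that
\begin{equation}\label{e.divisible}
n_j\mid\Phi(a,b)\quad\text{whenever } p\nmid a_j.
\end{equation}
Indeed, $\mathcal{H}=H^i(Z,L^aM^b)$ is a finitely generated $k[W]$-module with a compatible $G$-action, on which $C$ acts by $\chi=\chi_1^{-a_1}\cdots\chi_r^{-a_r}$. Regard $k$ as the residue field of $0\in W$. Since $\mathcal{H}$ has a finite free resolution,
\[ \dim_{k(W)}H^i(Z_0,L^aM^b)=\rank\mathcal{H}=\sum_l(-1)^l\dim_k\Tor_l^{k[W]}(\mathcal{H},k). \]
These Tor groups are computed by the Koszul complex $\mathcal{H}\otimes_k\bigwedge^\bullet W^*$. As $C$ acts trivially on $W$, they are finite-dimensional representations of $G$ on which $C$ acts by $\chi$. Now \eqref{e.divisible} follows from Lemma~\ref{lem.minimal}.

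By Snapper's theorem \cite[Chapter I]{Kl}, $\Phi$ is a polynomial of total degree $\le d$. For multi-indices $\alpha,\beta$ with $|\alpha|+|\beta|=d$, the constant $\Delta_a^\alpha\Delta_b^\beta\Phi$ is the intersection number $(L^{\cdot\alpha}\cdot M^{\cdot\beta})$ on $Z_0$, in which $L_i$ occurs $\alpha_i$ times and $M_i$ occurs $\beta_i$ times.

Suppose that $\alpha_j<n_j-1$ for some $j$. Apply to $\Phi$ all the differences in $\Delta_a^\alpha\Delta_b^\beta$ except those in the variable $a_j$, and set all variables other than $a_j$ equal to $0$. The result is an integer-valued polynomial $\psi(a_j)$ of degree $\le\alpha_j$. By \eqref{e.divisible}, Lemma~\ref{lem.numerical} applies to $\psi$ with $n=n_j$ and $m=\alpha_j$. We conclude that $p$ divides $(L^{\cdot\alpha}\cdot M^{\cdot\beta})$.

Finally, let $\gamma=(n_1-1,\dots,n_r-1)$. The projection formula gives $\delta_1=(L^{\cdot\gamma})$ and $\delta_2=((L')^{\cdot\gamma})$. Since $L_i'=L_i\otimes M_i$, we obtain
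\[ \delta_2=\sum_{0\le\alpha\le\gamma}\binom{\gamma}{\alpha}\,(L^{\cdot\alpha}\cdot M^{\cdot(\gamma-\alpha)})\equiv(L^{\cdot\gamma})=\delta_1\pmod p. \qedhere \]
\end{proof}

\section{Changing the chart}\label{sect.chart}

Let $\Omega$ be a $G$-field and let $\nu$ be a valuation on $\Omega$, trivial on $\ka$, with value group $A$ and residue field $\kappa$. Assume that $\nu$ is \emph{invariant}, i.e., $\nu(gx)=\nu(x)$ for all $g\in\cG$ and $x\in\Omega$. Then $\cG$ acts on the graded domain
\[ \gr\Omega=\bigoplus_{a\in A}\gr_a\Omega,\qquad \gr_a\Omega=\{x\mid\nu(x)\ge a\}/\{x\mid\nu(x)>a\}, \]
whose graded pieces are one-dimensional over $\kappa$. Its fraction field $\Omega_\nu$ is again a $G$-field.

Let $y\ne0$ be a covariant of $\Omega$ with values in $Y$. The least value $\nu(y)$ of its coordinates does not depend on the basis of $Y_{\ka}$. The image $\ini(y)$ of $y$ in $\gr_{\nu(y)}\Omega\otimes_{\ka}Y_{\ka}$ is a non-zero covariant of $\Omega_\nu$. If $y=(y_1,\dots,y_n)$ is non-degenerate, we write $y^*=(\ini(y_1),\dots,\ini(y_n))$. This is a non-degenerate covariant of $\Omega_\nu$.

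\begin{lem}\label{lem.initial}
Let $y_1,\dots,y_n$ be non-zero covariants of $\Omega$. If $(\ini(y_1),\dots,\ini(y_n))$ is generic, then so is $(y_1,\dots,y_n)$.
\end{lem}

\begin{proof}
Each coordinate of $\ini(y_j)$ is non-zero, so it is the initial form of the corresponding coordinate of $y_j$. In a non-trivial polynomial relation among the coordinates of $y_1,\dots,y_n$, the terms of least value would give a non-trivial relation among these initial forms.
\end{proof}

We keep the notation $C$, $V$, $W$, $P$ of Section~\ref{sect.degree}.

\begin{prop}\label{prop.chart}
Let $(v,w)$ be a chart of a $G$-field $\Omega$ with values in $V\oplus W$. Let $y$ be a non-degenerate covariant of $\Omega$ with values in $V$. Then there is an invariant valuation $\nu$ on $\Omega$, trivial on $\ka(w)$, such that $(y^*,w)$ is a chart of $\Omega_\nu$. In particular, $(y,w)$ is generic.
\end{prop}

Here $\ka(w)$ is viewed as a subfield of the residue field. The degeneration is necessary: for $G=C=\mu_p$, $\dim V=1$, $W=0$ and $\Omega=\ka(v)$, the covariant $y=v/(1+v^p)$ is not a chart.

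\begin{proof}
\emph{Step 1: the valuation.} Grade the polynomial ring $\ka[v,w]$ by $\ZZ^r$, placing the coordinates of $v_i$ in the degree given by the $i$th standard basis vector, and those of $w$ in degree $0$. Order $\ZZ^r$ lexicographically. Assigning to a polynomial the lowest degree of its homogeneous components defines an invariant valuation $\nu_0$ on $E=\ka(v,w)$. Its value group is $\ZZ^r$ and its residue field is $\kappa_0=\ka(P\times W)$.

For each of the finitely many extensions $\nu$ of $\nu_0$ to $\Omega$, let $d_\nu$ be the degree of the corresponding extension of henselizations. Then $\sum d_\nu=[\Omega:E]$, and by Ostrowski's theorem $d_\nu$ is divisible by the residue degree of $\nu$ over $\nu_0$; see \cite[Appendix A]{TW}. The group $\cG$ permutes the valuation rings of these extensions, preserving $d_\nu$, and its orbits have $p$-power cardinality. Since $p\nmid[\Omega:E]$, there is a $\nu$ with $\cG$-stable valuation ring and $p\nmid d_\nu$.

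The value group $A$ of $\nu$ is torsion-free and contains $\ZZ^r$ with finite index. So $A\simeq\ZZ^r$, and $\cG$ acts trivially on $A$. Thus $\nu$ is invariant, and its residue field $\kappa$ has degree prime to $p$ over $\kappa_0$.

\smallskip
\emph{Step 2: the values of $y$.} The $p$-group $C(k)$ acts trivially on $\kappa_0$. As $p\nmid[\kappa:\kappa_0]$, it acts trivially on $\kappa$. Hence it acts on each $\kappa$-line $\gr_a\Omega$ by a character $\theta(a)$, and $\theta\colon A\to C^*$ is a homomorphism.

Put $a_i=\nu(y_i)$. Since $y_i$ is a covariant with values in $V_i$, the group $C(k)$ acts on its coordinates by $\chi_i^{-1}$. So $\theta(a_i)=\chi_i^{-1}$. These characters form a basis of $C^*$, and therefore $a_1,\dots,a_r$ form a basis of $A/pA$. In other words, they freely generate a subgroup $A'\subset A$ of finite index prime to $p$.

\smallskip
\emph{Step 3: the residues of $y$.} The coordinates of $\ini(y_i)$ lie in a single $\kappa$-line and are not all zero, so they define a $\kappa$-point of $\PP(V_i)$. Together these give a $\cG$-fixed point $\xi'\in P(\kappa)$. In the same way $v$ gives a point $\xi\in P(\kappa)$, and $\ka(\xi,w)=\kappa_0$.

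Let $Z$ be the closure of the image of
\[ (\xi,\xi',w)\colon\Spec\kappa\to(P\times P\times W)_{\ka}. \]
It is $\cG$-stable, hence defined over $k$ and $G$-stable. We have $\kappa_0\subset\ka(Z)\subset\kappa$. Thus $\dim Z=d+\dim W$, and both $\delta_1=[\ka(Z):\kappa_0]$ and $[\kappa:\ka(Z)]$ are prime to $p$. By Proposition~\ref{prop.degree}, $\delta_2$ is prime to $p$ as well. It follows that $\kappa$ has finite degree prime to $p$ over $\kappa'=\ka(\xi',w)$.

\smallskip
\emph{Step 4: conclusion.} Choose a non-zero coordinate $z_i$ of $\ini(y_i)$ for each $i$. Then $\ka(y^*,w)=\kappa'(z_1,\dots,z_r)$. The degrees $a_i$ of the $z_i$ are linearly independent, so the $z_i$ are algebraically independent over $\kappa$. Hence $\ka(y^*,w)$ has transcendence degree $d+\dim W+r=\dim V+\dim W$ over $\ka$, and $(y^*,w)$ is generic. Moreover, $\gr\Omega$ is free of rank $[\kappa:\kappa']\,[A:A']$ over $\kappa'[z_1^{\pm1},\dots,z_r^{\pm1}]$. So this number, which is prime to $p$, equals $[\Omega_\nu:\ka(y^*,w)]$. The last assertion follows from Lemma~\ref{lem.initial}.
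\end{proof}

\section{The group $\ov G$}\label{sect.Gbar}

In this section $V$ is any faithful representation of $G$. The kernel of the action of $F(\ka)$ on $\ka(V)^T$ is normal and $\Gamma$-stable, so it defines a normal $k$-subgroup $S\subset F$. The sublattice $X(T)^S\subset X(T)$ is saturated and $\cG$-stable. It is therefore the character lattice of $\ov T=T/T_S$, for a subtorus $T_S$ which is defined over $k$ and normal in $G$. The group $\ov G=G/T_S$ is an extension of $F$ by $\ov T$.

\begin{prop}\label{prop.Gbar}
(a) There are a representation $\ov V$ of $\ov G$ and a dominant $G$-equivariant morphism $q\colon V\to\ov V$ which identifies $\ka(\ov V)$ with $\ka(V)^{T_S}$.

(b) The kernel $\ov S$ of $\ov G\to\GL(\ov V)$ maps isomorphically onto $S$.

(c) If $U$ is a representation of $\ov G$ which is faithful on $\ov S$, then $V\oplus U$ is a generically free representation of $G$.
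\end{prop}

\begin{proof}
Let $V_{\ka}=\bigoplus_{\lambda\in\Lambda}V_\lambda$ be the decomposition into non-zero weight spaces for $T$, and let $B$ be a basis of $V_{\ka}^*$ consisting of weight vectors. For $m\in\ZZ[B]$ write $x^m\in\ka(V)$ for the corresponding Laurent monomial and $\omega(m)\in X(T)$ for its weight. Since $V$ is faithful, $\omega\colon\ZZ[B]\to X(T)$ is surjective. Let $R$ be its kernel. The fields $\ka(V)^T$ and $\ka(V)^{T_S}$ are generated by the $x^m$ with $m\in R$ and with $\omega(m)\in X(T)^S$, respectively.

Let $g\in G(\ka)$ lie over $S$. If $x,x'\in B$ are distinct and have the same weight, then $g$ fixes $x/x'$, so by unique factorization it multiplies $x$ and $x'$ by the same scalar. Thus every $V_\lambda$ of dimension $\ge2$ is preserved by $g$, which acts on it by a scalar. The remaining weight spaces are permuted. Consequently $g$ permutes the lines spanned by the elements of $B$. This gives an action of $S(\ka)$ on $B$, for which $\omega$ is equivariant. It is trivial on $R$, because $g$ fixes $x^m$ for $m\in R$. We claim that
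\begin{equation}\label{e.lattice}
\omega^{-1}(X(T)^S)=\ZZ[B]^S.
\end{equation}
The inclusion $\supset$ is clear. If $\omega(m)$ is fixed by $S$, then $s\mapsto sm-m$ is a cocycle with values in the trivial module $R$. It is therefore a homomorphism from a finite group to a lattice, so it vanishes. This proves \eqref{e.lattice}.

(a) For an $S$-orbit $O\subset\Lambda$ let $V_O=\prod_{\lambda\in O}V_\lambda$, the product being taken in the symmetric algebra of $V_{\ka}$. Since $S$ is normal in $F$ and defined over $k$, the subspace $\bigoplus_OV_O$ is $\cG$-stable. Hence it descends to a representation $\ov V$ of $G$. Its weights $\sum_{\lambda\in O}\lambda$ lie in $X(T)^S$, so $T_S$ acts trivially on it. The map
\[ q\colon V\to\ov V,\qquad \sum_\lambda v_\lambda\mapsto\sum_O\prod_{\lambda\in O}v_\lambda \]
is $\cG$-equivariant. Each $O$ is either a single weight or consists of weights of multiplicity one. So the coordinates of $q$ are the monomials $x^m$, where $m$ runs over the sums of the $S$-orbits in $B$. These sums form a basis of $\ZZ[B]^S$, and (a) follows from \eqref{e.lattice}.

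(b) By \eqref{e.lattice}, $X(\ov T)=\ZZ[B]^S/R$. Thus $\ov T$ acts faithfully on $\ov V$, and its image consists of all diagonal transformations which fix the $x^m$ with $m\in R$. In particular $\ov S$ embeds in $F$. Its image lies in $S$, because $\ka(V)^T\subset\ka(\ov V)$. Conversely, an element of $G(\ka)$ lying over $s\in S(\ka)$ acts diagonally on $\ov V$ and fixes the $x^m$ with $m\in R$. It therefore acts as an element of $\ov T$, and so $s$ has a lift in $\ov S$.

(c) The torus $T$ acts freely on a dense open subset of $V\oplus U$, and the stabilizers of the points of this subset embed in the \'etale group $F$. It is thus enough to show that $F(\ka)$ acts faithfully on $\ka(V\oplus U)^T$; then no non-trivial element of $F(\ka)$ preserves a general $T$-orbit.

Suppose that $s$ acts trivially. Then $s\in S(\ka)$; let $\ov s\in\ov S(\ka)$ be its lift. Let $z\in U_{\ka}^*$ be a weight vector. Its weight lies in $X(T)^S$, so $zx^{-m}$ is $T$-invariant for some $m\in\ZZ[B]^S$. Now $\ov s$ fixes both $zx^{-m}$ and $x^m$, so it fixes $z$. Hence $\ov s$ acts trivially on $U$, and $s=1$.
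\end{proof}

\begin{rem}
If no element of $B$ vanishes at $v\in V(\ka)$, then by \eqref{e.lattice} the fibre of $q$ through $v$ is a $T_S$-orbit. So every element of $\ov S$ lifts to the stabilizer of $v$. Together with the argument for (c), this shows that the stabilizer of a general point of $V$ maps isomorphically onto $S$. Unlike $\ov S\subset\ov G$, this stabilizer is not a normal subgroup unless it is trivial.
\end{rem}

\section{Proof of Theorem~\ref{thm.main}(a) and (b)}\label{sect.ab}

Both parts will follow from the next proposition.

\begin{prop}\label{prop.key}
Suppose $V$ is a faithful representation of $G$ of dimension $\eta(G)$. Let $U$ be a representation of $\ov G$ which is minimal for $\ov S$, and let $W$ be a representation of $G/C(G)$. If a $G$-field $\Omega$ has a chart with values in $V\oplus W$, then every non-degenerate covariant of $\Omega$ with values in $V\oplus U$ is generic.
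\end{prop}

\begin{proof}
Let $(v,w)$ be the chart and $(v',u')$ the non-degenerate covariant. By Proposition~\ref{prop.known}(a), $V$ is minimal for $C(G)$. Apply Proposition~\ref{prop.chart} with $y=v'$, and put
\[ \Omega_1=\Omega_\nu,\qquad v_1=(v')^*,\qquad u_1=(u')^*. \]
Then $(v_1,w)$ is a chart of $\Omega_1$, and $u_1$ is a non-degenerate covariant of $\Omega_1$ with values in $U$. By Lemma~\ref{lem.initial} it suffices to show that $(v_1,u_1)$ is generic.

We first trade $w$ for invariants. Let $\Omega_2$ be the function field of $U$ over $\Omega_1$, with the diagonal action of $\cG$, and let $u$ be its tautological covariant with values in $U$. Then $(v_1,u,w)$ is a chart of $\Omega_2$. By Proposition~\ref{prop.Gbar}(c), $V\oplus U$ is generically free, so the no-name lemma gives
\[ \ka(v_1,u,w)=\ka(v_1,u,t), \]
where $t=(t_1,\dots,t_n)$ consists of $n=\dim W$ elements fixed by $\cG$. (Take for $t$ a basis of the twist of $W^*$ by the generic torsor of $V\oplus U$.) So $(v_1,u,t)$ is a chart of $\Omega_2$ with values in $V\oplus U\oplus k^n$, where $G$ acts trivially on $k^n$.

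Next we pass to $\ov G$. The fixed field $\Omega_3$ of $T_S(\ka)$ in $\Omega_2$ is a $\ov G$-field. It contains the coordinates of $u$, $u_1$ and $t$. By Proposition~\ref{prop.Gbar}(a),
\[ \ka(v_1,u,t)^{T_S}=\ka(q(v_1),u,t). \]
By Lemma~\ref{lem.artin}, the degree of $\Omega_3$ over this field is prime to $p$. Thus $(u,q(v_1),t)$ is a chart of $\Omega_3$ with values in $U\oplus\ov V\oplus k^n$.

Let $C'=C(\ov G)\cap\ov S$. Given a representation of $\ov G$, apply Proposition~\ref{prop.known}(a) to the intersection of its kernel with the normal $p$-subgroup $\ov S$. This shows that the representation is faithful on $\ov S$ if and only if it is faithful on $C'$. Hence
\begin{equation}\label{e.socle}
f(\ov G,\ov S)=f(\ov G,C'),
\end{equation}
and $U$ is minimal for $C'$. Moreover, $C'$ acts trivially on $\ov V\oplus k^n$. We may therefore apply Proposition~\ref{prop.chart} again, with $(G,C,V,W,y)$ replaced by $(\ov G,C',U,\ov V\oplus k^n,u_1)$. It shows that $(u_1,q(v_1),t)$ is generic.

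In particular, the coordinates of $u_1$ are algebraically independent over $\ka(q(v_1))=\ka(v_1)^{T_S}$. By Lemma~\ref{lem.artin}, $\Omega_3$ and $\ka(v_1)$ are linearly disjoint over this field. So the coordinates of $u_1$ remain algebraically independent over $\ka(v_1)$. As $v_1$ is generic, so is $(v_1,u_1)$.
\end{proof}

We now prove Theorem~\ref{thm.main}(a) and (b). Let $V$ be a $p$-faithful representation of dimension $\eta(G)$. Its kernel $N$ has order prime to $p$, so it lies in $T$, and $G'=G/N$ is an extension of $F$ by a torus. Every $p$-faithful representation of $G'$ is $p$-faithful for $G$, so $\dim V=\eta(G')$. Form $\ov G$ and $\ov S$ from $G'$ and $V$, and let $U$ be minimal for $\ov S$. By Proposition~\ref{prop.Gbar}(c), $V\oplus U$ is generically free for $G'$. Proposition~\ref{prop.known}(d) and the upper bound in Theorem~\ref{thm.lmmr} give
\[ \ed(G';p)=\ed(G;p)\le\rho(G)-\dim G\le\dim V+\dim U-\dim G. \]
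It remains to prove that
\begin{equation}\label{e.lower}
\ed(G';p)\ge\dim V+\dim U-\dim G'.
\end{equation}
For this we may assume that $G=G'$.

Choose a generically free representation $W$ of $G/C(G)$. Then $V\oplus W$ is generically free for $G$. Let $\tau$ be its generic torsor, defined over $K=k(V\oplus W)^G$. By the definition of $\ed(G;p)$, there exist a finite extension $K'/K$ of degree prime to $p$, a field $k\subset K_0\subset K'$ with $\trdeg_kK_0\le\ed(G;p)$, and a $G$-torsor $\tau_0$ over $K_0$, such that
\[ \tau\times_KK'\simeq\tau_0\times_{K_0}K'. \]
Decompose $V$ and $U$ into irreducible summands. The twist of a summand $Y$ by $\tau_0$ is a non-zero $K_0$-vector space, and a non-zero vector in it is a nowhere vanishing $G$-equivariant morphism $\tau_0\to Y$. Choosing one for each summand, we obtain a $G$-equivariant morphism $\varphi\colon\tau_0\to V\oplus U$.

Let $E=\ka(V\oplus W)$. The $E$-algebra $E\otimes_KK'$ has dimension prime to $p$, and $\cG$ acts on it through the first factor. The orbits of $\cG$ on its local factors have $p$-power cardinality, so some local factor is $\cG$-stable and has dimension prime to $p$. The residue field $\Omega$ of this factor is a $G$-field of degree prime to $p$ over $E$. Thus $\Omega$ has a chart with values in $V\oplus W$. The composite
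\[ \Spec\Omega\to(\tau\times_KK')\times_k\ka\to\tau_0\times_k\ka\xrightarrow{\ \varphi\ }(V\oplus U)_{\ka} \]
is a non-degenerate covariant. It is generic by Proposition~\ref{prop.key}. The residue field of any point of $\tau_0$ has transcendence degree at most $\trdeg_kK_0+\dim G$ over $k$. Therefore
\[ \dim V+\dim U\le\trdeg_kK_0+\dim G\le\ed(G;p)+\dim G, \]
which is \eqref{e.lower}. \qed

\section{Proof of Theorem~\ref{thm.main}(c)}\label{sect.c}

Let $N$, $V$ and $U$ be as in the preceding proof. Since $V\oplus U$ is generically free for $G/N$, \cite[Proposition 4.11]{BF} gives
\[ \ed(G/N)\le\dim V+\dim U-\dim G=\ed(G;p)\le\ed(G). \]
So part (c) is a consequence of the following lemma. Its first step is a uniform version of the reduction to finite subgroups in \cite[Section 5]{RS}.

\begin{lem}\label{lem.isogeny}
Let $N\subset T$ be a finite normal subgroup of $G$ of order prime to $p$. There is a homomorphism $G/N\to G$ such that $H^1(K,G/N)\to H^1(K,G)$ is surjective for every field $K\supset k$. In particular, $\ed(G)\le\ed(G/N)$.
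\end{lem}

\begin{proof}
Let $F'$ be as in Proposition~\ref{prop.known}(c), and choose a power $n$ of $p$ such that $F'\cap T$ lies in the $n$-torsion subgroup $T[n]$. Let $e$ be the order of the image of $\cG$ in $\op{Aut}X(T)$; it is a power of $p$. Put $A_1=F'\cdot T[n]$ and $A_2=F'\cdot T[ne]$.

We first show that every $G$-torsor $\tau$ over a field $K\supset k$ reduces to $A_2$. Under left translation, $G/A_1$ and $G/A_2$ are torsors for $T/T[n]$ and $T/T[ne]$. Identify these two tori with $T$ by means of the $n$th and the $ne$th power maps. The projection from the first to the second then becomes the $e$th power map. After twisting by $\tau$ we get two torsors under ${}^\tau T$, and
\[ [{}^\tau(G/A_2)]=e\cdot[{}^\tau(G/A_1)]\quad\text{in } H^1(K,{}^\tau T). \]
The Galois group of $K$ acts on $X({}^\tau T)=X(T)$ through a subgroup of the image of $\cG$. So ${}^\tau T$ is split by an extension of degree dividing $e$, and $e$ kills $H^1(K,{}^\tau T)$. Hence ${}^\tau(G/A_2)$ has a $K$-point, which means that $\tau$ reduces to $A_2$.

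Now choose a positive multiple $m$ of $|N|$ with $m\equiv1\pmod{ne}$. We have $G=T\cdot A_2$ and $T\cap A_2=T[ne]$. So $ta\mapsto t^ma$, for $t\in T$ and $a\in A_2$, is a well-defined endomorphism of $G$. It is trivial on $N$ and is the identity on $A_2$. Thus the inclusion $A_2\hookrightarrow G$ factors as $A_2\to G/N\to G$, and the surjectivity follows. A surjection of functors cannot increase essential dimension, which gives the last assertion.
\end{proof}

\section{An additivity theorem}\label{sect.additive}

Let $k$ be any field of characteristic $\ne p$, and let $H$ be an algebraic $k$-group, not necessarily smooth, such that $H^0(\ka)$ is solvable. Extend scalars to $k^{(p)}$. As this field is perfect, $H_{\mathrm{red}}$ is a smooth subgroup and its unipotent radical $H_u$ is defined over $k^{(p)}$. The connected component of $H'=H_{\mathrm{red}}/H_u$ is a torus. The number of Sylow $p$-subgroups of the component group of $H'$ is prime to $p$, so one of them is Galois-stable. Let $H^\flat$ be its preimage in $H'$. This is a group of the form \eqref{e.basic}.

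\begin{lem}\label{lem.solvable}
$\ed_k(H;p)=\ed(H^\flat;p)=\rho(H^\flat)-\dim H^\flat$.
\end{lem}

\begin{proof}
We may assume that $k=k^{(p)}$. Let $K\supset k$ be $p$-closed, hence perfect. The map $H^1(K,H_{\mathrm{red}})\to H^1(K,H)$ is bijective, since both sets are the Galois cohomology of $H(K_{\mathrm{alg}})$.

The map $H^1(K,H_{\mathrm{red}})\to H^1(K,H')$ is bijective too. Indeed, the quotients of the derived series of $H_u$, and all their twisted forms over $K$, are smooth connected commutative unipotent groups. Over a perfect field such groups are successive extensions of copies of $\mathbb{G}_a$, so their $H^1$ and $H^2$ vanish, and we can apply \cite[I.5.5, I.5.6]{Se}.

A morphism of Galois cohomology functors which is bijective over all $p$-closed fields preserves essential $p$-dimension \cite[Proposition 3.4]{LMMR1}. So $\ed(H;p)=\ed(H';p)$. Passing from a smooth group to a subgroup of finite index prime to $p$ also preserves it \cite[Lemma 4.1]{MR}. This gives the first equality. The second is Theorem~\ref{thm.main}(a).
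\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.additive}]
We can take $(H_1\times H_2)^\flat=H_1^\flat\times H_2^\flat$. By Lemma~\ref{lem.solvable} and Theorem~\ref{thm.main}(a), it is then enough to show that $\rho(G_1\times G_2)=\rho(G_1)+\rho(G_2)$ for groups $G_1,G_2$ of the form \eqref{e.basic} over a $p$-closed field. We use \cite[Lemma 8.2]{LMMR1}, which goes back to \cite[Theorem 5.1]{KM}: for any algebraic groups $G_i$ and central subgroups $C_i\simeq\mu_p^{r_i}$,
\begin{equation}\label{e.f-additive}
f(G_1\times G_2,C_1\times C_2)=f(G_1,C_1)+f(G_2,C_2).
\end{equation}

Let $V_i$ be a $p$-faithful representation of $G_i$ of dimension $\eta(G_i)$, and let $G=G_1\times G_2$. Since $C(G)=C(G_1)\times C(G_2)$, Proposition~\ref{prop.known}(a) and \eqref{e.f-additive} show that $V=V_1\oplus V_2$ is $p$-faithful of dimension $\eta(G)$. The field of invariants of a product of tori acting factorwise on $V_1\oplus V_2$ is generated by the invariants of the two factors. It follows that $S=S_1\times S_2$, $\ov G=\ov G_1\times\ov G_2$ and $\ov S=\ov S_1\times\ov S_2$. By \eqref{e.socle} and \eqref{e.f-additive},
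\[ f(\ov G,\ov S)=f(\ov G_1,\ov S_1)+f(\ov G_2,\ov S_2). \]
Now apply Theorem~\ref{thm.main}(b) to $G$, $G_1$ and $G_2$.
\end{proof}

\section{Semi-direct products and lattices}\label{sect.lattice}

\begin{proof}[Proof of Theorem~\ref{thm.lattice}]
Consider the $\ka$-vector space with basis $(e_\lambda)_{\lambda\in\Lambda}$. Let $T$ act on $e_\lambda$ by $\lambda$, and let $F(\ka)\rtimes\Gamma$ act semilinearly by permuting the basis. This descends to a representation $V$ of $G$. Its kernel acts trivially on $\Lambda$, hence on $X(T)$, and so lies in $T$. As $\Lambda$ generates a subgroup of finite index prime to $p$, $V$ is $p$-faithful. Conversely, the weights of any $p$-faithful representation form a stable subset of $X(T)$ generating a subgroup of finite index prime to $p$. Thus $\eta(G)=|\Lambda|=\rank R+\dim T$.

The field $\ka(V)^T$ is the fraction field of the group algebra $\ka[R]$, on which $F$ acts through its action on $R$. So the group $S$ in the statement is the group $S$ of Section~\ref{sect.Gbar}. We have $\ov G=\ov T\rtimes F$. The subgroup $S\subset F\subset\ov G$ fixes the coordinates of $q$, so it equals $\ov S$. Restricting representations from $\ov G$ to $F$, and inflating them from $F$ to $\ov G$, we see that $f(\ov G,\ov S)=f(F,S)$. The theorem now follows from Theorem~\ref{thm.main}.
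\end{proof}

\begin{exa}\label{ex.norm}
Let $k$ be $p$-closed and let $F\ne\{1\}$ be a constant $p$-group. Let $T$ be the split torus with $X(T)=\ZZ[F]/\ZZ\sigma$, where $\sigma$ is the sum of the elements of $F$, and let $G=T\rtimes F$.

The sum of the coefficients defines a surjection $X(T)\to\ZZ/p\ZZ$. A set generating a subgroup of index prime to $p$ must contain some $\lambda$ outside its kernel. Let $F_0$ be the stabilizer of $\lambda$. Since $H^1(F_0,\ZZ)=0$, $\lambda$ lifts to an $F_0$-invariant element of $\ZZ[F]$, whose coefficient sum is divisible by $|F_0|$. So $F_0=\{1\}$, and the orbit of $\lambda$ has $|F|$ elements. We may therefore take $\Lambda$ to be the image of $F$ in $X(T)$. Then $R=\ZZ\sigma$ and $S=F$, and Theorem~\ref{thm.lattice} gives
\[ \ed(G)=\ed(G;p)=1+f(F,F). \]
The lower bound of Theorem~\ref{thm.lmmr} is $1$ for every $F$. If $p$ is odd and $F$ is the Heisenberg group of order $p^3$, then $\rho(G)-\eta(G)=f(F,F)=p$, whereas the $p$-rank of $S$ is $2$.
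\end{exa}

\end{document}
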